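# Clustering, communities and geometry in sparse latent space graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We describe the local limits of all sparse random graphs whose vertices carry i.i.d. hidden labels and whose edges are independent given the labels. The label space and the connection rule may depend on the number of vertices in any way. Every such limit is a generalized random intersection graph: a tree of overlapping communities, each of which is a Poisson random connection model. These trees are exactly the random rooted graphs that are site percolation clusters for every retention probability. If expected degrees are bounded and all labels have asymptotically the same expected subgraph counts, then the limit is a free product of a Poisson tree and of invariant random graphs on unimodular locally compact groups. No symmetry or doubling condition is assumed. This gives a precise sense in which clustering implies geometry.

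## 1. Introduction

Social networks have few edges per vertex and yet many triangles. Two explanations of this fact are in common use. In the first, advanced by Newman, Watts and Strogatz [21], vertices belong to overlapping groups and links are formed within groups. Bloznelis [4] showed that the resulting active random intersection graph also accounts for the $k^{-1}$ decay of clustering with the degree $k$. In the second, vertices lie in a hidden metric space and triangles reflect the triangle inequality. Krioukov [15] argued, by an approximate entropy calculation, that strong and evenly spread clustering implies geometry. The claim is still debated; see [7].

Both explanations use the same scheme. Each vertex receives an independent label, such as a set of attributes or a point of a space. Two vertices are then linked with a probability that depends on their labels. The usual approach is to fix a connection rule and compute its clustering. We ask the opposite question: what can produce clustering in this scheme at all?

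The answer is that the two known mechanisms, used together, are the only ones in the homogeneous case, and that the first of them is universal. Whatever the labels and the rule, a sparse graph of this kind is locally a union of communities that overlap in a tree-like way, as in a random intersection graph. If all vertices are statistically alike, then each community is a single edge or is generated by an invariant kernel on a locally compact group. The groups are not part of the data. We construct them from the subgraph counts.

Section 2 treats general latent space graphs and Section 3 the homogeneous ones. All proofs are in Section 4.

We write $[G]_r$ for the ball of radius $r$ about the root of $G$, and $|F|$ for the number of vertices of $F$. Random rooted graphs *converge locally* if $[G]_r$ converges in distribution for every $r$. This is weak convergence of the root components in the Polish space $\mathcal G_*$ of connected, locally finite rooted graphs [1]. The *law* of a rooted graph always means that of its root component. All measurable spaces are standard Borel. A 2-connected graph has at least three vertices.

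## 2. Latent space graph

Let $(S_n,\pi_n)$ be a probability space and let $W_n:S_n^2\to[0,1]$ be symmetric and measurable. Vertices $v_1,\dots,v_n$ receive independent labels $x_1,\dots,x_n$ with law $\pi_n$. Given the labels, each pair $v_i,v_j$ is linked independently with probability $W_n(x_i,x_j)$. We denote this graph by $G_n$ and root it at $v_1$. The active graph $G_s(n,m,P)$ of [4] is the case where labels are sets and $W_n(D,D')=\mathbb I\{|D\cap D'|\ge s\}$.

We call $\{G_n\}$ *sparse* if $|[G_n]_r|=O_P(1)$ for every $r$. This is the same as tightness in $\mathcal G_*$. It holds whenever the degrees of $v_1$ are uniformly integrable [2].

### 2.1. Local limit

A *rooted space* $\mathbf A=(A,\mu,K,\rho)$ consists of a $\sigma$-finite measure space, a symmetric measurable $K:A^2\to[0,1]$ and a measurable $\rho:A\to[0,1]$. The vertices of the graph $G(\mathbf A)$ are a root and the points of a Poisson process with intensity $\mu$. Independently, points $y,z$ are linked with probability $K(y,z)$, and $y$ is linked to the root with probability $\rho(y)$.

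Let $\mathcal T$ be a space of types. For $t\in\mathcal T$, let $\mathbf A_t=(\mathbb R_+,dy,K_t,\rho_t)$ be a rooted space and let $\tau_t:\mathbb R_+\to\mathcal T$. All functions are assumed jointly measurable. Start with a root of random type. Each vertex of type $t$ becomes the root of an independent copy of $G(\mathbf A_t)$. The points $y$ of this copy are its children and receive the types $\tau_t(y)$. If the root component of the resulting graph is almost surely locally finite, we call it a *community tree*.

To explain the name, call a kernel *irreducible* if its space cannot be split into two sets of positive measure between which it vanishes a.e. Every rooted space splits as

$$A=A_0\cup A_1\cup A_2\cup\cdots,\qquad A_0=\Big\{y:\int K(y,z)\,\mu(dz)=0\Big\},\tag{2.1}$$

where $K$ is irreducible on each $A_a$, $a\ge1$, and vanishes a.e. off $\bigcup_{a\ge1}A_a^2$; see [5, Lemma 5.17]. A vertex and its children in $A_a$, $a\geq1$, form a *community*. A vertex and an adjacent child in $A_0$ form a two-element community, called a *bridge*. Adjacent vertices always share a community, and the bipartite incidence graph of vertices and communities has no cycles.

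**Theorem 2.1.** *Let $\{G_n\}$ be a sparse sequence of latent space graphs. Then every subsequential local limit of $\{G_n\}$ is a community tree.*

There is no moment condition and no assumption on $W_n$. In particular, the theorem covers sparse graphs $G_s(n,m,P)$ with arbitrary $s=s_m$, including the range where the edge probability formula of [4] fails.

Community trees also have an intrinsic description. The *$p$-cluster* of a countable rooted graph is the root component obtained when each non-root vertex is retained independently with probability $p$.

**Theorem 2.2.** *For a random element $G$ of $\mathcal G_*$, the following are equivalent.*

*(a) $G$ has the law of a community tree.*

*(b) For every $p\in(0,1]$, $G$ has the law of the $p$-cluster of some random countable rooted graph.*

*(c) $G$ is a local limit of locally finite $p_n$-clusters of random countable rooted graphs, with $p_n\to0$.*

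Thus every sparse random sample from a much larger network, whatever that network is, looks locally like a community tree.

**Example 1.** The limits of the inhomogeneous random graphs of [5] have $K_t=0$, so all edges are bridges. At the other extreme, the limit of a random geometric graph has a single infinite community and needs only one generation.

Trees of finite communities are known as limits of particular models; see [6, 11, 16]. A model interpolating between intersection graphs and spatial graphs is studied in [3]. The equivalence of (a) and (b) is a graph analogue of Mecke's characterization of Cox processes by thinning [20]. Theorem 2.1 is a counterpart, at bounded mean degree, of the graphon representation of dense graph limits [18].

### 2.2. Clustering coefficient and degree

As in [4], put

$$\alpha=\mathbf P(v_2\sim v_3\mid v_1\sim v_2,\ v_1\sim v_3),$$

and let $\alpha^{[k]}$ be the same probability conditioned also on $d(v_1)=k$.

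Consider the rooted space of the root of a community tree, split as in (2.1). Let $\lambda_a=\int_{A_a}\rho$. For $a\ge1$, let $\alpha_a\in[0,1]$ be the clustering coefficient within $A_a$, defined by

$$\alpha_a\lambda_a^2=\iint_{A_a^2}\rho(y)K(y,z)\rho(z)\,dy\,dz.$$

Put $\Lambda=\sum_{a\ge0}\lambda_a$ and $\Theta=\sum_{a\ge1}\alpha_a\lambda_a^2$.

**Corollary 1.** *If $G_n$ converges locally, then $\mathbf P(d(v_1)=k)\to p_k=\mathbf E(\Lambda^ke^{-\Lambda})/k!$. For every $k\ge2$ with $p_k>0$,*

$$\alpha^{[k]}\to\frac{\mathbf E(\Theta\Lambda^{k-2}e^{-\Lambda})}{k!\,p_k}.\tag{2.2}$$

**Example 2.** In the clustered active graph of [4], a vertex lies in one clique for each $s$-subset of its attributes. All these cliques have the same mass $\lambda_a=c$. Hence $\Theta=c\Lambda$, and (2.2) becomes $c\,p_{k-1}/(kp_k)$, the formula of [4]. The same $k^{-1}$ scaling results whenever there are no bridges and $\alpha_a\lambda_a$ is constant, whether or not the communities are cliques.

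## 3. Homogeneous graph

For a finite connected graph $F$ with root $o$, put

$$t(F,o;\mathbf A)=\int\prod_{u\sim o}\rho(y_u)\prod_{uv\in E(F-o)}K(y_u,y_v)\prod_{u\ne o}\mu(dy_u).$$

This is the expected number of injective homomorphisms $F\to G(\mathbf A)$ that send $o$ to the root. Let $\mathbf S_n(x)=(S_n,n\pi_n,W_n,W_n(x,\cdot))$. We call $\{G_n\}$ *homogeneous* if:

(i) there is $\Delta<\infty$ such that $n\int W_n(x,y)\,\pi_n(dy)\le\Delta$ for all $n$ and $x$;

(ii) for every $(F,o)$, the random variable $t(F,o;\mathbf S_n(x_1))$ converges in probability to a constant.

No group is assumed to act on $S_n$.

### 3.1. Local limit

A *geometry* consists of:

- a unimodular, locally compact, second countable group $L$ with a Haar measure $dg$;
- a countable set $I$ of *roles*;
- measurable functions $w_{ab}:L\to[0,1]$, $a,b\in I$, with $w_{ab}(g)=w_{ba}(g^{-1})$.

Each role $a$ defines a rooted space $\mathbf L_a$ on $L\times I$. Its measure is Haar measure times counting measure, and

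$$K\big((g,b),(g',c)\big)=w_{bc}(g^{-1}g'),\qquad \rho(g,b)=w_{ab}(g).$$

Write $\lambda_a=\sum_b\int w_{ab}(g)\,dg$.

Take a countable, possibly empty, family of geometries, and let $R$ be the disjoint union of their sets of roles. Take $\lambda_0\ge0$ and assume that $\lambda=\lambda_0+\sum_{a\in R}\lambda_a$ is finite. The *free product* is the following community tree with types in $R\cup\{0\}$.

The root has type $0$. For each role $a\ne b$, a vertex of type $b$ becomes the root of an independent copy of $G(\mathbf L_a)$, whose points $(g,c)$ receive the type $c$. Every vertex also has a Poisson$(\lambda_0)$ number of bridges to children of type $0$. Thus each vertex plays each role exactly once.

**Theorem 3.1.** *Assume (i) and (ii). Then $G_n$ converges locally to a free product. The constant in (ii) does not depend on $o$. Denoting it by $t(F)$, we have*

$$t(F)=\prod_{B\text{ block of }F}t(B),\qquad t(K_2)=\lambda,\qquad t(B)=\sum_{a\in R}t(B,o;\mathbf L_a)\tag{3.1}$$

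*where the last formula holds for every 2-connected $B$ and every vertex $o$ of $B$.*

The converse holds for amenable groups, and hence for all compact, abelian and nilpotent ones.

**Theorem 3.2.** *Every free product of geometries with amenable groups is the local limit of a homogeneous sequence of latent space graphs.*

The proof of Theorem 3.1 also describes the limits of vertex-transitive graphs of arbitrary degree.

**Corollary 2.** *Let $H_n$ be finite vertex-transitive graphs of degrees $d_n\ge1$. Assume that $\hom(F,H_n)/(|H_n|d_n^{|F|-1})\to t(F)$ for every connected $F$. Then $t$ has the form (3.1), with $\lambda=1$.*

This normalization was introduced by Frenkel [9], who constructed limit objects for sequences of large essential girth. Those sequences correspond to $R=\varnothing$.

Two earlier results are closest to Theorem 3.1. Lovász and Szegedy [19] showed that a limit of dense vertex-transitive graphs carries a transitive action of a compact group. Hrushovski [12] obtained homogeneous spaces as limits of approximately homogeneous graphs under a doubling condition, namely that balls of radius 2 are covered by boundedly many balls of radius 1. Theorem 3.1 needs neither density nor doubling. Doubling already fails for intersection graphs, and the free product describes what happens in its absence.

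### 3.2. Clustering coefficient and geometry

**Corollary 3.** *Assume (i), (ii) and $\lambda>0$. Then $\alpha$ and all $\alpha^{[k]}$, $k\ge2$, converge to*

$$\alpha_*=\lambda^{-2}\sum_{a\in R}\alpha_a\lambda_a^2 .$$

*If $\alpha_*>0$, then $\lambda_a\ge\alpha_*\lambda$ for some role $a$. So a single geometric community supplies at least the fraction $\alpha_*$ of the expected degree of every vertex.*

**Example 3.** The trivial group with one role and $w=1$ gives a clique of Poisson size. For fixed $s<x$ and $\binom ms\sim\beta n$, the graph $G_s(n,m,\delta_x)$ converges to the free product of $\binom xs$ such geometries. The group $\mathbb R^d$ with $w$ the indicator of a ball gives the random geometric graph. The trivial group with three roles, where only the pairs $\{1,2\}$ and $\{1,3\}$ are linked, gives complete bipartite communities with unequal sides.

**Remark 1.** By the Gleason–Yamabe theorem [22], each group $L$ has an open subgroup that is a Lie group modulo a compact normal subgroup. The Lie group may be trivial, as Example 3 shows. So clustering implies geometry only if zero-dimensional geometries are admitted, and only community by community.

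### 3.3. Concluding remarks

Our results are local, and we obtain no rates of convergence. We do not determine which non-amenable groups occur in Theorem 3.1; for discrete groups this is a question of soficity type. The passive graph of [4] is in general not a latent space graph. For example, with sets of size three its limiting degree is always even, so its limit is not a community tree in our sense.

## 4. Proofs

We first give two general lemmas. We then prove the results of Section 2 and, after them, those of Section 3.

We use the Mecke formula and the Harris inequality for Poisson processes [17, Theorems 4.4 and 20.4]. The latter extends to events that increase in both points and edges, by first conditioning on the points. We also use three standard facts.

(F1) If the mixtures $\int\xi\,\nu_n(d\xi)$ of laws on $\mathcal G_*$ are tight, then so are the measures $\nu_n$. This follows from Markov's inequality and Prokhorov's theorem.

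(F2) (Aldous–Hoover; see [13, Chapter 7].) Consider an exchangeable random graph on $\mathbb N$ with vertex marks in a Polish space, whose restrictions to disjoint sets are independent. Its law can be generated from i.i.d. uniform variables $U_i$, with marks $f(U_i)$ and conditionally independent edges of probabilities $K(U_i,U_j)$.

(F3) (Jankov–von Neumann; see [14, 18.1].) A Borel subset of a product of two Polish spaces admits a universally measurable selection over its projection.

### 4.1. General lemmas

For a law $\xi$ on $\mathcal G_*$, let $t_\xi(F,o)$ be the expected number of root-preserving injective homomorphisms from $(F,o)$. Call $\xi$ *$\Delta$-bounded* if $t_\xi(F,o)\le\Delta^{|F|-1}$ for all finite connected $(F,o)$.

**Lemma 1.** *A $\Delta$-bounded law is determined by $t_\xi$. If the $\xi_n$ are $\Delta$-bounded and $t_{\xi_n}\to t$ pointwise, then $\xi_n$ converges to a law $\xi$ with $t_\xi=t$.*

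*Proof.* Let $(F,o)$ have radius at most $r$. For a root-preserving embedding $\phi$ of $F$ as an induced subgraph, let $X_\phi$ count the vertices outside the image that are adjacent to the image of $[F]_{r-1}$. Then $\phi$ is an isomorphism onto the ball of radius $r$ if and only if $X_\phi=0$. We have

$$\mathbb I\{X_\phi=0\}=\sum_j(-1)^j\binom{X_\phi}{j}.$$

The expectation of $\sum_\phi\binom{X_\phi}j$ is a finite linear combination of values of $t_\xi$, and it is at most $\Delta^{|F|-1}(|F|\Delta)^j/j!$. So the series may be integrated term by term, which proves the first claim.

The bounds for paths make $\{\xi_n\}$ tight. The square of a count of injective homomorphisms is a finite sum of such counts, so these counts are uniformly integrable. Hence every limit point $\xi$ satisfies $t_\xi=t$, and the first claim applies. ∎

A *cell* is an irreducible triple $(A,\mu,K)$ with $0<\int K(y,z)\,\mu(dz)\le\Delta$ a.e. Write $K_y=K(y,\cdot)\in L^2(\mu)$ and $Tf(y)=\langle K_y,f\rangle$. The operator $T$ is bounded and self-adjoint. For an integrable $u:A\to[0,1]$ with $\int u>0$, put

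$$h_u=\sum_{k\ge1}(2\Delta)^{-k}T^ku .$$

This function is integrable and at most 1. It is not a.e. zero, and $Th_u\le2\Delta h_u$. Irreducibility therefore gives $h_u>0$ a.e.

A cell is *reduced* if $y\mapsto K_y$ is injective off a null set. Any cell is made reduced by identifying points with equal $K_y$, as for graphons [18, Chapter 13]. The quotient measure is $\sigma$-finite because $h_u(y)$ depends only on $K_y$. If $\rho$ is replaced by its conditional expectation on the quotient, the numbers $t(F,o;\mathbf A)$ do not change. An *isomorphism* of cells is an isomorphism of measure spaces, modulo null sets, that preserves the kernel.

Let $u_1,u_2:A\to[0,1]$ be integrable. The *profile* $\sigma(A,u_1,u_2)$ is the list of the numbers

$$\int\prod_{ij\in E(F)}K(y_i,y_j)\prod_{i\in U_1}u_1(y_i)\prod_{i\in U_2}u_2(y_i)\prod_{i\in V(F)}\mu(dy_i).\tag{4.1}$$

Here $F$ is a finite graph, $U_1,U_2\subset V(F)$, and each component of $F$ meets $U_1\cup U_2$.

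**Lemma 2.** *Let $A,A'$ be reduced cells with $\sigma(A,u_1,u_2)=\sigma(A',u_1',u_2')$ and $\int u_1>0$. Then some isomorphism $A\to A'$ carries $u_1,u_2$ to $u_1',u_2'$.*

*Proof.* We adapt the Gromov–Vershik reconstruction argument [10, Chapter 3½]. Let $h=h_{u_1}$, and sample $y_1,y_2,\dots$ independently from $\nu=h\mu/\int h\,d\mu$. Record:

- the numbers $h(y_i)$ and $\langle TK_{y_i},TK_{y_j}\rangle$, including $i=j$;
- conditionally independent indicators with means $u_1(y_i)$, $u_2(y_i)$ and $K(y_i,y_j)$, $i<j$.

These variables are bounded. Their mixed moments are convergent series in the numbers (4.1), divided by powers of $\int h$, which is also such a series. So the record has the same law for $A$ and $A'$. Couple the two samples so that their records agree.

For a.e. $y$, the vector $K_y$ is orthogonal to $\ker T$. Hence $y\mapsto TK_y$ is injective off a null set, and we use it to regard $A$ as a subset of a separable Hilbert space. Do the same for $A'$. The samples are dense in the supports of $\nu$ and $\nu'$, and they have the same mutual distances. So $y_i\mapsto y_i'$ extends to an isometry of the supports.

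By the law of large numbers, the measures $\nu$, $h\nu$, $u_1\nu$, $u_2\nu$ and $K\,\nu^{\otimes2}$ are almost surely the weak limits of empirical measures weighted by the recorded variables. The isometry therefore carries them to their primed counterparts. Since $h>0$, it also carries $\mu$ to $\mu'$. ∎

### 4.2. Latent space graph

Let $\mathcal X$ be the closure of the set of laws of graphs $G(\mathbf A)$ with $\mu(A)<\infty$. Given a rooted space $\mathbf A$ and a measurable $\tau:A\to\mathcal X$, let $G(\mathbf A,\tau)$ be obtained from $G(\mathbf A)$ by attaching at each point $y$ an independent graph of law $\tau(y)$, rooted at that point.

**Lemma 3.** *Every $\xi\in\mathcal X$ is the law of some $G(\mathbf A,\tau)$ with $(A,\mu)=(\mathbb R_+,dy)$.*

*Proof.* The argument is of concentration–compactness type. We collect the part of the label space in which two vertices near the root can have common neighbours. We then show that paths leaving this part do not return.

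Let $\Gamma_n=G(S_n,\mu_n,K_n,\rho_n)$ converge locally to $\xi$, where the $\mu_n$ are finite. We pass to subsequences without further mention. Replacing $S_n$ by $S_n\times[0,1]$, we may assume that $\rho_n$ is the indicator of a set $A_{n,1}$. The measures $\mu_n(A_{n,1})$ are bounded, since the root degrees are tight. Put $d_n(y)=\int K_n(y,z)\,\mu_n(dz)$, and define

$$f_{n,k}(z)=\int_{A_{n,k}}\mathbb I\{d_n(y)\le k\}K_n(y,z)\,\mu_n(dy),\qquad A_{n,k+1}=A_{n,k}\cup\{f_{n,k}\ge1/k\}.$$

Markov's inequality gives $\mu_n(A_{n,k+1})\le(1+k^2)\mu_n(A_{n,k})$. Hence $M_k=\sup_n\mu_n(A_{n,k})$ is finite.

*Step 1: tightness.* Add to $\Gamma_n$ an extra vertex at $y$, and let $b_{n,r}(y)$ be the size of the ball of radius $r$ about it. We claim that for all $k$ and $r$,

$$\lim_{M\to\infty}\sup_n\int_{A_{n,k}}\mathbf P\big(b_{n,r}(y)>M\big)\,\mu_n(dy)=0.\tag{4.2}$$

Split the Poisson process into $k$ independent parts of intensity $\mu_n/k$. A vertex in $A_{n,j+1}\setminus A_{n,j}$, $j<k$, has a neighbour in $A_{n,j}$ from an unused part with probability at least $1-e^{-1/k^2}$. So an extra vertex in $A_{n,k}$ is within distance $k$ of the root with probability at least $c_k=(1-e^{-1/k^2})^k$.

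Let $N$ be the number of points in $A_{n,k}$. By the Harris inequality and the Mecke formula, the integral in (4.2) is at most

$$c_k^{-1}\,\mathbf E\big(N\,\mathbb I\{|[\Gamma_n]_{k+r}|>M\}\big).$$

The Cauchy–Schwarz inequality and tightness of $\Gamma_n$ now give (4.2).

It follows that only $O_P(1)$ vertices lie within distance $r$ of the points in $A_{n,k}$. It also follows that

$$\lim_{M\to\infty}\sup_n\mu_n\{y\in A_{n,k}:d_n(y)>M\}=0.\tag{4.3}$$

*Step 2: choice of a cutoff.* The numbers $e_n(j,k)=\int_{A_{n,k}}f_{n,j}\,d\mu_n$ increase in $k$ and are at most $jM_j$. We may assume that $e_n(j,k)\to e(j,k)$ for all $j,k$. Choose $k_n\to\infty$ so slowly that $e_n(j,k_n)\to\sup_ke(j,k)$ for every $j$. Put $A_n=A_{n,k_n}$.

For $j\le k\le k_n$, the expected number of edges between $A_{n,j}\cap\{d_n\le j\}$ and $A_n\setminus A_{n,k}$ is $e_n(j,k_n)-e_n(j,k)$. Apply this with a large $j'$ in place of $j$, and use (4.3). We obtain, for every $j$,

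$$\lim_{k}\limsup_n\mathbf P(\text{an edge joins }A_{n,j}\text{ to }A_n\setminus A_{n,k})=0.$$

Let $\mathcal E_{n,k,r}$ be the event that some path of length at most $r$ from the root has all its other vertices in $A_n$, but not all of them in $A_{n,k}$. Induction on $r$ gives

$$\lim_k\limsup_n\mathbf P(\mathcal E_{n,k,r})=0.\tag{4.4}$$

*Step 3: no return.* Fix $k$ and $r\ge1$, and write $B=A_{n,k}$. An *excursion* is a path of length at most $2r$ between distinct points of $B$ whose second vertex is a point outside $A_n$.

Let $Z$ be the set of points outside $A_n$ that lie within distance $2r$ of a point of $B$. Let $q_n(y)$ be the probability that an extra vertex at $y$ has a neighbour in $Z$. With $j=k_n-1$, every $z\in Z$ satisfies $f_{n,j}(z)<1/j$. Hence, for large $n$ and any $M$,

$$\int_Bq_n\,d\mu_n\le\mu_n\{y\in B:d_n(y)>j\}+M_k\,\mathbf P(|Z|>M)+M/j .$$

By Step 1,

$$\int_Bq_n\,d\mu_n\to0.\tag{4.5}$$

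By the Mecke formula, the probability that $\Gamma_n$ has an excursion tends to zero.

*Step 4: independence.* Let $\tau_n(y)\in\mathcal X$ be the law of

$$G\big(S_n,\mu_n,K_n,\ K_n(y,\cdot)\,\mathbb I_{S_n\setminus A_n}\big).$$

Take the subgraph of $\Gamma_n$ induced by the root and the points $y_1,\dots,y_N$ of $B$. Attach to it independent graphs of laws $\tau_n(y_i)$, and call the result $\Gamma_{n,k}$. We claim that

$$\lim_k\limsup_n d_{\rm TV}\big([\Gamma_n]_r,[\Gamma_{n,k}]_r\big)=0.\tag{4.6}$$

Let $Y$ be the graph on the points outside $B$. Add $y_i$ to $Y$, keeping only those of its edges that lead outside $A_n$. Let $C_i$ be the ball of radius $r$ about $y_i$ in this graph.

If there is no excursion, then the $C_i$ are disjoint, and no vertex of $C_i-y_i$ is adjacent to $y_j$ for $j\ne i$. If $\mathcal E_{n,k,r+1}$ also fails, then no $y_i$ reached from the root in at most $r$ steps inside $B$ has a neighbour in $A_n\setminus B$. In that case $[\Gamma_n]_r$ is the ball of radius $r$ of the graph obtained by attaching each $C_i$ at $y_i$. By (4.4), it remains to replace the $C_i$ by independent balls of the correct laws.

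Condition on $y_1,\dots,y_N$. Explore the balls one after another, each time ignoring the points already found, and call the results $C_i^-$. Before the $i$th exploration, the unused points form a Poisson process of intensity at most $\mu_n|_{S_n\setminus B}$. No edge among them, or from them to $y_i$, has been examined. Add independent points to restore the full intensity. This gives a ball $C_i^+\supset C_i^-$ that has the law of $C_i$ and is independent of the earlier explorations.

If there is no excursion, then $C_i^-=C_i$ for all $i$. Therefore

$$0\le\mathbf E\sum_i\Big(\frac1{|C_i^-|}-\frac1{|C_i^+|}\Big)=\mathbf E\sum_i\Big(\frac1{|C_i^-|}-\frac1{|C_i|}\Big)\to0 .$$

The sizes are integers, and $\max_i|C_i^-|=O_P(1)$. So $C_i=C_i^+$ for all $i$ with probability tending to one.

Finally, the law of $C_i^+$ differs from that of the ball under $\tau_n(y_i)$ by at most $q_n(y_i)$. Indeed, the two balls agree unless the latter contains a point of $B$. Now (4.5) gives (4.6).

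*Step 5: the limit.* Choose decreasing numbers $\omega_k>0$ with $\sum_k\omega_kM_k\le1$. On $\bigcup_kA_{n,k}$, define the level $\ell_n(y)=\min\{k:y\in A_{n,k}\}$. Sample an infinite i.i.d. sequence from $\omega_{\ell_n(y)}\mu_n(dy)$, placing the missing mass on an isolated dummy point of level $0$. Mark each sampled point by $(\ell_n(y),\tau_n(y))$, with a fixed second mark for the dummy point. Link the points according to $K_n$.

These marked graphs are tight by (4.2) and (F1). A limit satisfies the hypotheses of (F2). So it is represented by functions $\ell$ and $\tau$ on $[0,1]$ and a kernel $K$, where $\tau$ takes values in the closed set $\mathcal X$. Put

$$A=\{\ell\ge1\},\qquad\mu(du)=du/\omega_{\ell(u)},\qquad\rho=\mathbb I\{\ell=1\}.$$

Take the first Poisson$(1/\omega_k)$ sampled points. Retain those of level $j$ with probability $\omega_k/\omega_j$ for $1\le j\le k$, and discard the rest. This produces the marked Poisson graph on $A_{n,k}$ and, in the limit, the one on $\{1\le\ell\le k\}$. Attaching finitely many independent graphs is continuous in their laws. Hence $\Gamma_{n,k}$ converges locally to the part $\Gamma_{\infty,k}$ of $G(\mathbf A,\tau)$ built on the levels up to $k$.

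By (4.6), $\Gamma_{\infty,k}$ converges locally to $\xi$ as $k\to\infty$. Its balls increase to those of $G(\mathbf A,\tau)$, which are therefore finite and have the laws prescribed by $\xi$. The space $(A,\mu)$ is atomless and $\sigma$-finite, so it is isomorphic to an interval of $\mathbb R_+$. Extend $K$ and $\rho$ by zero, and $\tau$ by a constant. ∎

**Lemma 4.** *Every local limit of mixtures of laws from $\mathcal X$ is the law of a community tree.*

*Proof.* By (F1), the limit is itself a mixture $\int\xi\,\nu_0(d\xi)$ over $\mathcal X$.

Triples $(K,\rho,\tau)$ on $\mathbb R_+$ form a Polish space under convergence in measure on bounded sets. The law of the part of $G(\mathbf A,\tau)$ built on $[0,k]$ depends continuously on the triple. A triple represents $\xi$ if and only if these laws converge to $\xi$ as $k\to\infty$. So the relation "represents" is Borel.

By Lemma 3 and (F3), for any probability $\nu_j$ on $\mathcal X$ there is a Borel choice of triples $(K_{j,\xi},\rho_{j,\xi},\tau_{j,\xi})$ that represents $\nu_j$-almost every $\xi$. We take jointly measurable versions. Starting from $\nu_0$, let $\nu_{j+1}$ be the image of $\nu_j(d\xi)\,e^{-y}dy$ under $\tau_{j,\xi}(y)$.

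Use the types $(j,\xi)$, where $j$ is the generation, and give the root the type $(0,\xi)$ with $\xi\sim\nu_0$. Almost surely, the triple of every vertex of type $(j,\xi)$ represents $\xi$. Stop the construction at generation $j$, and attach a graph of law $\xi$ at each vertex of type $(j,\xi)$. By induction on $j$, the result has the law $\int\xi\,\nu_0(d\xi)$. For $j>r$, its ball of radius $r$ is that of the full construction. ∎

*Proof of Theorem 2.1.* Let $N$ be Poisson with mean $n-n^{2/3}$, and consider the graph on $v_1,\dots,v_{N+1}$. With probability tending to one, it arises from $G_n$ by deleting $o(n)$ vertices. By symmetry and sparsity, these vertices miss $[G_n]_r$ with probability tending to one. Given $x_1$, the law of the new graph belongs to $\mathcal X$. Apply Lemma 4. ∎

*Proof of Theorem 2.2.* For (a)⇒(b), run the construction with intensity $1/p$ and take the $p$-cluster. Deleting a vertex separates its descendants from the root, so we recover the construction with intensity 1. The implication (b)⇒(c) is trivial.

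Assume (c). By truncation, we may take the host graphs to be finite. Place a Poisson number of points, with mean $-\log(1-p_n)$, at each non-root vertex of the host, and link points as their sites are linked. The occupied sites may serve as the retained vertices. Given these sites, each holds more than one point with probability $O(p_n)$. By tightness, the Poisson graphs have the same local limit as the clusters. Lemma 4 gives (a). ∎

*Proof of Corollary 1.* By symmetry, $\alpha^{[k]}$ is the expected proportion of adjacent pairs among the neighbours of $v_1$, given that $d(v_1)=k$. This passes to the local limit. Given the type of the root, its degree is Poisson$(\Lambda)$, and its neighbours are i.i.d. with density $\rho/\Lambda$. Two of them are adjacent with probability $\Theta/\Lambda^2$. ∎

### 4.3. Homogeneous graph

**Lemma 5.** *If $\xi$ is the law of a free product, then*

$$t_\xi(F,o)=\prod_B\Big(\lambda_0\,\mathbb I\{B=K_2\}+\sum_{a\in R}t(B,o_B;\mathbf L_a)\Big),$$

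*where $B$ runs over the blocks of $F$, and $o_B$ is the vertex of $B$ nearest to $o$.*

*Proof.* In a copy of $F$, each block is a bridge or lies in one of the graphs $G(\mathbf L_a)$. The vertices of $B-o_B$ are then children in that community, because the parent lies on every path from the root to them. The Mecke formula expresses $t_\xi(F,o)$ as a sum of integrals over the positions of these children.

Integrate out a block that has no further block beyond it. Its vertex $o_B$ plays each role $a$ once, either as a parent or as a child at some position $(g,a)$. By left invariance, the integral is $t(B,o_B;\mathbf L_a)$ in both cases. A bridge contributes $\lambda_0$. Sum over these choices and repeat. ∎

**Lemma 6.** *Let $\xi\in\mathcal X$ be $\Delta$-bounded. Assume that $t_\xi(F,o)=t(F)$ does not depend on $o$ and is multiplicative over blocks. Then $\xi$ is the law of a free product, and (3.1) holds.*

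*Proof.* Represent $\xi$ by $G(\mathbf A,\tau)$ as in Lemma 3, and split $A$ as in (2.1). Discard the parts $A_a$, $a\ge1$, with $\lambda_a=0$. Let $\mathbf A_a$ and $\rho_a$ be the restrictions of $\mathbf A$ and $\rho$ to the remaining parts.

Put $d(y)=\int K(y,z)\,dz$. Counting paths that end in a star gives $\int(T^k\rho)\,d^j\le\Delta^{k+1+j}$ for all $j,k\geq0$. So $d\le\Delta$ a.e. on $\{T^k\rho>0\}$. By irreducibility, these sets cover almost all of $A_a$. Thus each $A_a$ is a cell.

A 2-connected subgraph through the root uses no edge of the attached graphs, and it lies in one community. Therefore

$$t(K_2)=\lambda_0+\sum_{a\geq1}\lambda_a,\qquad t(F)=\sum_{a\geq1}t(F,o;\mathbf A_a)\quad\text{for 2-connected }F.\tag{4.7}$$

From now on we use only (4.7), so we may assume that the cells are reduced.

*Step 1: exchanging the root with a neighbour.* Consider the finite measure $\rho_a(y)\,\mu(dy)$ on the disjoint union of the cells. Let $\mathsf M$ and $\mathsf M'$ be its images under

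$$y\mapsto\sigma(A_a,\rho_a,K_y)\qquad\text{and}\qquad y\mapsto\sigma(A_a,K_y,\rho_a).$$

We claim that

$$\mathsf M=\mathsf M'.\tag{4.8}$$

The two measures have the same total mass. The coordinates (4.1) are bounded, and a product of coordinates is again a coordinate. So it suffices to compare the integrals of a single coordinate $(F,U_1,U_2)$.

Form $\hat F$ by adding adjacent vertices $o_1,o_2$, joined to $U_1$ and $U_2$ respectively. The two integrals are $\sum_at(\hat F,o_1;\mathbf A_a)$ and $\sum_at(\hat F,o_2;\mathbf A_a)$. If $\hat F$ is 2-connected, both equal $t(\hat F)$ by (4.7).

In general, put $P_j(x)=1-(1-x)^j$, and insert into (4.1) the factor

$$\prod_{i\in V(F)}P_j\big(h_{u_1}(y_i)\big)\,P_j\big(h_{u_2}(y_i)\big).$$

Expanding it gives a uniformly convergent series of coordinates. Since $P_j(0)=0$, in each term every vertex of $F$ has its own new paths to $o_1$ and to $o_2$. The corresponding graph is 2-connected, as it is built from the edge $o_1o_2$ by adding ears. So the two modified integrals agree. As $j\to\infty$, the inserted factor increases to 1 a.e. This proves (4.8).

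*Step 2: countably many orbits.* Restrict (4.8) to the coordinates with $U_2=\varnothing$. The marginal of $\mathsf M$ is purely atomic, with an atom at each $\sigma(A_b,\rho_b,0)$. Lemma 2 therefore gives two facts.

(A) For almost every $y\in A_a$ with $\rho_a(y)>0$, the pair $(A_a,K_y)$ is isomorphic to some $(A_b,\rho_b)$.

(B) Every pair $(A_b,\rho_b)$ occurs in this way on a set of positive measure.

Fix a maximal set $I$ of indices with isomorphic cells, and identify these cells with a single cell $(A,\mu,K)$. Let $L$ be its automorphism group. It is a closed subgroup of the orthogonal group of $L^2(\mu)$ in the strong topology, hence Polish, and it commutes with $T$. The orbits $O_a=L\rho_a$, $a\in I$, are Borel subsets of $L^2(\mu)$; see [14, 15.14].

Let $\hat\mu$ be the image of $\mu$ under $y\mapsto K_y$. It is $L$-invariant, and (B) gives $\hat\mu(O_a)>0$ for every $a\in I$.

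The set $E=\{y:K_y\in\bigcup_aO_a\}$ is invariant modulo null sets. By (A), each $\rho_a$ vanishes a.e. outside $E$, and hence so does each element of each $O_a$. Thus $K=0$ a.e. on $E\times(A\setminus E)$. By irreducibility, $\hat\mu$ is carried by $\bigcup_aO_a$.

*Step 3: local compactness.* For $v\in L^2(\mu)$ and $c>0$,

$$\hat\mu\{f:\langle f,v\rangle>c\}=\mu\{Tv>c\}<\infty.\tag{4.9}$$

By invariance, all $\varepsilon$-balls centred in $O_a$ have the same $\hat\mu$-measure. This measure is positive, since $O_a$ is separable and $\hat\mu(O_a)>0$. It follows that

$$\{f\in O_a:\langle f,v\rangle\ge c\}\quad\text{is totally bounded.}\tag{4.10}$$

Otherwise $\{f:\langle f,v\rangle>c/2\}$ would contain infinitely many disjoint such balls, contrary to (4.9).

Fix $a$, and let

$$V=\{\gamma\in L:\langle\gamma\rho_a,\rho_a\rangle\ge\|\rho_a\|^2/2\}.$$

This is a closed symmetric neighbourhood of the identity. Let $\mathcal V$ be the set of $f\in L^2(\mu)$ for which $Vf$ is totally bounded. By (4.10), $\rho_a\in\mathcal V$.

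Let $f\in O_b$. Since $h_{\rho_a}>0$, we have $c=\langle f,T^k\rho_a\rangle>0$ for some $k$. Cover $T^kV\rho_a$ by finitely many balls of radius $c/(2\|f\|)$, with centres $v_j$. For $\gamma\in V$ we have $\langle\gamma f,T^k\gamma\rho_a\rangle=c$, so $\langle\gamma f,v_j\rangle\ge c/2$ for some $j$. By (4.10), $f\in\mathcal V$.

Thus $\mathcal V$ is a closed subspace containing almost every $K_y$, and so it contains the range of $T$. This range includes a positive function, and it generates the $\sigma$-algebra because the cell is reduced. Moreover, $\mathcal V$ is closed under $(f_1,\dots,f_j)\mapsto\varphi(f_1,\dots,f_j)$ for Lipschitz $\varphi$ with $\varphi(0)=0$. Hence $\mathcal V=L^2(\mu)$.

Every sequence in $V$ therefore has a subsequence that converges strongly, together with its inverses. So $V$ is compact and $L$ is locally compact. The stabilizer $L_a\subset V$ of $\rho_a$ is compact, and this holds for every $a$.

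*Step 4: Haar measure.* Fix a left Haar measure $dg$. By (4.9), the restriction of $\hat\mu$ to $O_a$ defines a locally finite invariant measure on $L/L_a$. So it is the image of $m_a\,dg$ under $g\mapsto g\rho_a$, for some $m_a>0$.

Choose the identifications of the cells so that $\rho_a=\rho_b$ whenever $O_a=O_b$. Let $N_a$ be the number of $b\in I$ with $O_b=O_a$. It is finite because $\sum_b\lambda_b<\infty$. Let $J\subset I$ contain one index for each orbit.

For a.e. $g$, there is a point $\psi_b(g)\in A$ with $K_{\psi_b(g)}=g\rho_b$. Put $w_{ab}(g)=\rho_a(\psi_b(g))$. For almost all $g,g'$,

$$K\big(\psi_a(g),\psi_b(g')\big)=(g\rho_a)\big(\psi_b(g')\big)=w_{ab}(g^{-1}g').\tag{4.11}$$

In particular, $w_{ab}(g)=w_{ba}(g^{-1})$ after a change on a null set.

*Step 5: unimodularity.* We use a mass transport argument. Let $\delta$ be the modular function, so that $\int f(g^{-1})\,dg=\int f(g)\delta(g)^{-1}dg$. Consider the map

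$$(a,b,g)\mapsto\sigma(A,\rho_a,g\rho_b),\qquad a,b\in J,\ g\in L.$$

Note that $\sigma(A,g\rho_a,\rho_b)=\sigma(A,\rho_a,g^{-1}\rho_b)$. So the parts of $\mathsf M$ and $\mathsf M'$ that come from $I$ are the images under this map of

$$N_am_b\,w_{ab}(g)\,dg\qquad\text{and}\qquad N_bm_a\,w_{ab}(g)\,\delta(g)^{-1}dg .$$

By Lemma 2, the profile determines the class $I$, the indices $a,b$ and the double coset $L_agL_b$. The function $\delta$ is constant on this double coset, since the stabilizers are compact. Hence the ratio of the two densities is a function of the profile, and it is Borel by Lusin's separation theorem. By (4.8), this ratio equals 1 a.e. That is,

$$\delta(g)\,m_b/N_b=m_a/N_a\qquad\text{for a.e. }g\text{ with }w_{ab}(g)>0 .$$

Define $\eta$ on $A$ by $\eta(\psi_a(g))=\delta(g)m_a/N_a$. By (4.11), $\eta(y)=\eta(z)$ for almost all pairs with $K(y,z)>0$. Irreducibility makes $\eta$ constant a.e. Hence $\delta\equiv1$, and after rescaling $dg$ we have $m_a=N_a$ for all $a$.

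*Step 6: conclusion.* We have shown that $(L,I,w)$ is a geometry. Since $m_b=N_b$, the map $(g,b)\mapsto\psi_b(g)$ from $L\times I$ to $A$ preserves measure. It pulls $K$ and $\rho_a$ back to the kernel and the root function of $\mathbf L_a$. So $t(F,o;\mathbf A_a)=t(F,o;\mathbf L_a)$ for all $(F,o)$.

Do this for every class $I$, and form the free product with the parameter $\lambda_0$. Then (4.7) and multiplicativity give (3.1). By Lemma 5, the free product has the expected subgraph counts $t$. By Lemma 1, its law is $\xi$. ∎

*Proof of Theorem 3.1.* By (i) and bounded convergence, the constant in (ii) is the limit of $\int t(F,o;\mathbf S_n(x))\,\pi_n(dx)$. This integral does not depend on $o$. If $F$ is the union of two graphs that share only $o$, then $t(F,o;\mathbf S_n(x))$ factorizes. Hence $t$ is multiplicative over blocks.

By (ii), we can choose points $z_n\in S_n$ with $t(F,o;\mathbf S_n(z_n))\to t(F)$ for all $(F,o)$. By Lemma 1, the laws of $G(\mathbf S_n(z_n))$ converge to some $\xi\in\mathcal X$ with $t_\xi=t$. The laws of $G_n$ are also $\Delta$-bounded and have the same limiting counts, so they too converge to $\xi$. Apply Lemma 6. ∎

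*Proof of Corollaries 2 and 3.* For Corollary 2, give each vertex of $H_n$ the mass $1/d_n$. Let $K$ be the adjacency matrix, and let $\rho$ be one of its rows. For this rooted space, $t(F,o;\mathbf A)$ is the normalized homomorphism count. It is at most 1, does not depend on $o$, and is multiplicative over blocks. Apply Lemmas 1 and 6.

For Corollary 3, we have $\alpha\to t(K_3)/\lambda^2=\alpha_*$. The variables $\Lambda$ and $\Theta$ in (2.2) are constant, so $\alpha^{[k]}$ has the same limit. Finally, if $\alpha_*>0$, then $\alpha_*\lambda^2\le\sum_{a\in R}\lambda_a^2\le\lambda\max_{a\in R}\lambda_a$. ∎

*Proof of Theorem 3.2.* We construct an active intersection graph whose attributes carry geometry. By monotone convergence and a diagonal argument, we may assume that $R$ is finite.

For each geometry, fix a set $\Phi\subset L$ of finite positive measure $|\Phi|$. For each role $a$ of that geometry, a vertex independently chooses a uniform position $g_a\in\Phi$ and a uniform attribute $j_a\in\{1,\dots,\lceil n/|\Phi|\rceil\}$. Put

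$$W_n=\min\Big\{1,\ \frac{\lambda_0}n+\sum_{a,b}\mathbb I\{j_a=j_b'\}\,w_{ab}(g_a^{-1}g_b')\Big\},$$

where $a,b$ run over pairs of roles of the same geometry. Then (i) holds with $\Delta=\lambda$.

Fix a root label whose attributes within each geometry are distinct; this has probability $1-o(1)$. Expand $t(F,o;\mathbf S_n(x))$, at first without the minimum. Each term assigns to every edge either a bridge or a pair of roles. Split each vertex of $F$ according to the roles used at it, and detach the bridges.

The term is $O(n^{|F|-1-q})$, where $q$ is the number of edges in a spanning forest of the split graph. We have $q\ge|F|-1$, with equality if and only if every cycle of $F$ survives the splitting. So the leading terms are those in which each 2-connected block uses no bridge and just one role at each of its vertices. The minimum matters only when some pair has two different contributions. The same count, applied with a double edge, shows that this changes the result by $O(1/n)$.

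As $n\to\infty$, we therefore obtain the integrals of Lemma 5, with the positions in each community restricted to $\Phi$. The result is at most the product in Lemma 5.

Since $L$ is amenable and unimodular, for every compact $Q\subset L$ and every $\varepsilon>0$ we can choose $\Phi$ so that $gQ\subset\Phi$ for all but an $\varepsilon$-fraction of $g\in\Phi$; see [8]. As $Q$ increases to $L$ and $\varepsilon\to0$, the average over the root label tends to that product. Together with the upper bound, this gives convergence in probability. A diagonal choice of $\Phi=\Phi_n$ yields (ii), and Lemma 1 identifies the local limit. ∎
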